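\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\esp}{{\mathbb E}}
\newcommand{\pro}{{\mathbb P}}
\newcommand{\car}{\mathbf 1}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Jc}{{\mathcal J}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Zc}{{\mathcal Z}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\vac}{|0\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
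\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]

\title[Conductivity of interacting Anderson insulators]{On the low temperature conductivity of interacting Anderson insulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lattice fermions and spins with finite range interactions in a strong random potential, in any dimension and at positive density. The hopping amplitudes and interaction strengths are also random, with distributions that may be narrow. At fixed coupling and large inverse temperature $\beta$, we prove that the Kubo conductivity of charge or energy with relaxation time $\tau$ has mean at most $\beta^{2d+6}/\tau$, uniformly in the volume, for all $\tau\le\exp((\log\beta)^p)$. The exponent $p$ can be taken large when the disorder is strong. Thus, on these time scales, transport is slower than any power of the temperature. No assumption is made on gaps or level spacings.
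\end{abstract}

\maketitle

\section{Introduction}

A quantum particle on a lattice does not diffuse if the potential is sufficiently disordered. This was predicted by Anderson \cite{And} and has long been a theorem \cite{FS,AM}. For a gas of independent fermions it leads to strong bounds on the conductivity at low frequency \cite{KLM}.

If the particles interact, then at positive temperature each of them may use the others as a heat bath. Fleishman and Anderson \cite{FA} asked whether short range interactions alone can restore conduction in a cold Anderson insulator. The perturbative analyses of \cite{GMP,BAA} give a conductivity that is exactly zero below a critical temperature. It was later argued that rare hot or weakly disordered regions leave a small but nonzero conductivity, especially in dimension $d\ge2$ \cite{DHMS,DH17}. In both pictures transport is slower than any power of the temperature. To our knowledge, no statement of this kind has been proved for $d\ge2$. The obstacles are that the system has no spectral gap, and that cooling it does not weaken the interaction.

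The closest rigorous results are those on \emph{asymptotic localization} \cite{Huv,DH14,DHP}. They show that transport is slower than any power of a coupling constant, over times longer than any inverse power of that constant. They therefore require the coupling to tend to zero. At fixed coupling, localization is known for a bounded number of particles \cite{AW}, and there are several results for chains. These include Imbrie's diagonalization under a hypothesis on level spacings \cite{Imb}, the absence of normal heat conduction \cite{DGHP}, localization in fixed energy intervals for the XXZ chain \cite{EK}, and decay of ground state correlations for quasi-periodic potentials \cite{Mas}.

Our aim is to treat the limit of low temperature at fixed coupling, in every dimension. Informally, the result is as follows:
\begin{quote}
given $p>1$, if the disorder is strong enough, then for all large $\beta$ and all finite $\Lambda\subset\Z^d$ the conductivity with relaxation time $\tau$ satisfies
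\begin{equation}\label{eq:intro}
\esp\,\sigma_\Lambda(\beta,\tau)\ \le\ \frac{\beta^{2d+6}}{\tau}\qquad\text{for }0<\tau\le e^{(\log\beta)^p}.
\end{equation}
\end{quote}
In a metal one expects the left side to stay bounded away from zero as $\tau$ grows. Decay like $1/\tau$ is the response of a dielectric. At the largest $\tau$ allowed, the right side of \eqref{eq:intro} is smaller than any power of $1/\beta$.

The result has two limitations. First, as in the work on asymptotic localization, there is an upper cutoff on the time. We do not take $\tau\to\infty$ at fixed $\beta$, and so we do not decide between \cite{BAA} and \cite{DHMS}. Second, as in \cite{Imb}, all the couplings are random. Their distributions may be concentrated on short intervals, but the proof does not cover constant couplings.

One step of the proof parallels, and takes its terminology from, work of Klopp and Schenker on the one-particle model \cite{KS}. They attach to each eigenfunction its own \emph{onset length}, beyond which localization sets in. They then count the eigenfunctions with large onset length by following them through generations of nested boxes, and they observe that a level spacing estimate of merely logarithmic strength is enough for this. We attach an onset length to each resonant site of the many-body system. It is the first scale at which the local Hamiltonian around the site has a gap large enough for that scale. We show that large onset lengths are rare. At inverse temperature $\beta$, only sites whose onset length exceeds a large power of $\log\beta$ are thermally active. These form dilute puddles, which exchange charge and energy extremely slowly. In \cite{KS} the spacing estimate is an input. Here it has to be proved along with the count.

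\subsection{Outline of the paper}
The results are stated in \S\ref{sec:results}, which ends with an overview of the proof. In \S\ref{sec:normal} we construct a normal form for the Hamiltonian away from the puddles. The count of large onset lengths is in \S\ref{sec:count}, and the transport bounds are in \S\ref{sec:transport}. The appendix contains an inequality for the level spacings of analytic families of matrices, on which \S\ref{sec:count} rests.

\section{Formal statement of results}\label{sec:results}

\subsection{Assumptions}
Each site $x\in\Z^d$ carries either one fermionic mode or one spin $\frac12$, with lowering operator $a_x$ and $n_x=a_x^*a_x$. An operator is \emph{supported} in $X$ if it is a polynomial in $a_x,a_x^*$, $x\in X$. For fermions, an \emph{observable} is an even polynomial, and an operator is \emph{homogeneous} if it is even or odd. For spins, all conditions on parity are void. We use the max-norm on $\Z^d$. For finite $\Lambda\subset\Z^d$ and $0<\varepsilon\le1$, let
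\begin{equation}\label{eq:H}
H_\Lambda\ =\ \sum_{x\in\Lambda}\omega_xn_x+\varepsilon\sum_{\alpha:\,X_\alpha\subset\Lambda}J_\alpha W_\alpha .
\end{equation}
Strong disorder means small $\varepsilon$. The chemical potential is included in $\omega_x$. We write $B(x,\rho)$ and $B(X,\rho)$ for the sets of points of $\Lambda$ within distance $\rho$ of $x$ and of $X$. We assume the following.
\begin{enumerate}
\item[(A1)] Each $W_\alpha$ is a nonrandom self-adjoint observable with $\|W_\alpha\|\le1$, supported in a set $X_\alpha$ with at least two points. There is an integer $r$ such that $\diam X_\alpha\le r$ and each site lies in $X_\alpha$ for at most $r$ indices $\alpha$. We fix a point $x_\alpha\in X_\alpha$.
\item[(A2)] The variables $\omega_x$ and $J_\alpha$ are independent and take values in $[-1,1]$. They have densities whose total variation on $\R$ is at most $C_{\rm TV}$.
\item[(A3)] We are given self-adjoint observables $q_x$, $x\in\Lambda$, possibly random, with $q_x$ supported in $B(x,r)$, $\|q_x\|\le2$, and $[H_\Lambda,\sum_xq_x]=0$.
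\end{enumerate}

\begin{Rem}
1) The basic example is the interacting Anderson model
\[
H_\Lambda=\sum_x\omega_xn_x+\varepsilon\sum_{\{x,y\}}\big(t_{xy}(a_x^*a_y+a_y^*a_x)+U_{xy}n_xn_y\big),
\]
where $\{x,y\}$ runs over nearest neighbors and $t_{xy},U_{xy}$ are uniform on any two subintervals of $[-1,1]$. For spins this is an XXZ model in a random field. The choice $q_x=n_x$ gives the electric conductivity. 2) The energy density $q_x=\omega_xn_x+\varepsilon\sum_{x_\alpha=x,\,X_\alpha\subset\Lambda}J_\alpha W_\alpha$ satisfies (A3) in every model with $\varepsilon\le1/r$. 3) The densities of the $\omega_x$ may be positive at $0$. In that case the gap is of order $1/\#\Lambda$ already for $\varepsilon=0$. 4) Each mode has its own potential, so spin degenerate electrons are not covered.
\end{Rem}

\subsection{Main results}
Let $\av{O}=\tr(\varrho\,O)$ with $\varrho=e^{-\beta H_\Lambda}/\tr e^{-\beta H_\Lambda}$, and let $O(t)=e^{itH_\Lambda}Oe^{-itH_\Lambda}$. The dipole moment in the first coordinate direction is $\Xi=\sum_xx_1q_x$, and the current is $I=i[H_\Lambda,\Xi]$. In an eigenbasis of $H_\Lambda$, with energies $E_i$ and Gibbs weights $\pi_i$, the \emph{conductivity measure} is
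\begin{equation}\label{eq:Sigma}
\Sigma_\Lambda^\beta=\frac1{\#\Lambda}\sum_{E_i\ne E_j}w_{ij}\,|I_{ij}|^2\,\delta_{E_i-E_j},\qquad w_{ij}=\frac{\pi_j-\pi_i}{E_i-E_j}>0
\end{equation}
(compare \cite{KLM,BP}). Kubo's formula with relaxation time $\tau$ reads
\begin{equation}\label{eq:Kubo}
\sigma_\Lambda(\beta,\tau)=\int\frac{\tau}{1+\nu^2\tau^2}\,\Sigma^\beta_\Lambda(d\nu).
\end{equation}
This is also the linear response of the current to a field switched on at rate $1/\tau$.

\begin{Th}\label{thr:1}
Assume (A1)--(A3) and let $p>1$. There are $\varepsilon_0>0$ and $\beta_0$, depending only on $p,d,r,C_{\rm TV}$, such that for $\varepsilon\le\varepsilon_0$, $\beta\ge\beta_0$ and every finite $\Lambda$,
\[
\esp\,\sigma_\Lambda(\beta,\tau)\le\beta^{2d+6}\,\tau^{-1}\qquad\text{for all }0<\tau\le e^{(\log\beta)^p}.
\]
\end{Th}

The integrand in \eqref{eq:Kubo} is at least $\tau/2$ for $|\nu|\le1/\tau$, so we obtain the following.

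\begin{Cor}
Under the same hypotheses, $\esp\,\Sigma^\beta_\Lambda([-\nu,\nu])\le2\beta^{2d+6}\nu^2$ for all $\nu\ge e^{-(\log\beta)^p}$. In particular, for any vague limit point of $\esp\,\Sigma_\Lambda^\beta$ as $\Lambda\uparrow\Z^d$, the mass at $\nu=0$ (the Drude weight) is $O(\beta^{-n})$ for every $n$.
\end{Cor}

Theorem \ref{thr:1} follows from a form of dynamical localization at thermal frequencies. Let
\begin{equation}\label{eq:filter}
\gamma_\beta(t)=(4\pi\beta^2)^{-1/2}e^{-t^2/4\beta^2},\qquad \overline O=\int\gamma_\beta(t)\,O(t)\,dt .
\end{equation}

\begin{Th}\label{thr:2}
Assume (A1), (A2) and let $p>1$. There are $\varepsilon_0>0$ and $\beta_0$, depending only on $p,d,r,C_{\rm TV}$, such that the following holds for $\varepsilon\le\varepsilon_0$, $\beta\ge\beta_0$, $\Lambda$ finite and $x\in\Lambda$. With probability at least $1-e^{-\beta/2}$,
\[
\big|\av{[\overline O(t),O']}\big|\le(1+|t|)\,e^{-(\log\beta)^p}\|O\|\,\|O'\|
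\]
for all $t\in\R$, all observables $O$ supported in $B(x,r)$, and all observables $O'$ supported outside $B(x,\beta^2/2)$.
\end{Th}

We now define the onset lengths. Given $a\in(0,1)$, a large $L_1$ and a small $g>0$, set
\[
L_0=1,\qquad L_{k+1}=L_k^{3/2}\quad(k\ge1),\qquad\delta_k=g^{L_k^a}.
\]
Let $\gap(H)$ be the difference between the two lowest eigenvalues of $H$, counted with multiplicity. A \emph{hierarchy} consists of sets $\Lambda\supset S_0\supset S_1\supset\cdots$ and partitions $\Pc_k$ of $\Lambda$ into \emph{blocks}, built as follows.

We take $S_0=\{x:|\omega_x|<g\}$, and $\Pc_0$ is the partition into points. The points of $S_0$ are the \emph{active clusters of generation} $0$. For $k\ge1$, the \emph{clusters of generation} $k$ are the connected components of $S_{k-1}$, where points at distance at most $100L_k$ are joined. For such a cluster $A$, let $R(A)$ be the union of the blocks of $\Pc_{k-1}$ that meet $B(A,L_k)$. Then $\Pc_k$ consists of the sets $R(A)$ and the remaining blocks of $\Pc_{k-1}$. Some of the clusters are declared \emph{resolved}. This is allowed only if
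\begin{equation}\label{eq:resolved}
\diam A\le L_k^{4/5}\qquad\text{and}\qquad\gap(H_{R(A)})\ge\delta_k .
\end{equation}
The other clusters are \emph{active}, and $S_k$ is their union.

By induction, $R(A)\subset B(A,2L_k)$, and the blocks of $\Pc_k$ that miss $S_k$ have diameter at most $5L_k$. In particular $\Pc_k$ is indeed a partition. The \emph{onset length} of a site is $\ell_x=\inf\{L_k:x\notin S_k\}$.

\begin{Th}\label{thr:3}
Assume (A1), (A2). There is $a_0=a_0(d,r)>0$ with the following property. Let $0<a\le a_0$, and take $L_1$ large enough, then $g$ small enough, then $\varepsilon$ small enough, independently of $\Lambda$. Then there is a random hierarchy such that, for all $x\in\Lambda$ and $k\ge1$,
\begin{equation}\label{eq:count}
\sum_{A\ni x}e^{\#A}\,\pro\big(A\text{ is an active cluster of generation }k\big)\le L_k^{-6d}.
\end{equation}
In particular, $\pro(\ell_x>L_k)\le L_k^{-6d}$.
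\end{Th}

The right side of \eqref{eq:count} is a constant times $|\log\delta_k|^{-6d/a}$. Thus Theorem \ref{thr:3} is a many-body counterpart both of the count of onset lengths and of the logarithmic spacing hypothesis (SE) in \cite{KS}.

\subsection{Outline of the proof}
Away from $S_k$ we conjugate $H_\Lambda$, up to a small error, to a sum of local terms that annihilate a product state. We use a Newton scheme of the kind familiar from the stability theory of gapped phases \cite{BHM}, with a geometry of resonant blocks as in \cite{FS,Imb}. The place of the gap is taken by a \emph{cooling inequality}. It says that an excitation far from $S_k$ allows one to extract energy by a local operation.

To bound the probability that a cluster remains active, we follow the sum of the logarithms of the inverse spacings between the low levels of its block. If the couplings between the blocks of the previous generation are multiplied by $s$, then at $s=0$ these blocks are independent. The normal form controls the spectrum for complex $s$. A Harnack inequality then shows that restoring the couplings typically increases the sum by a logarithmic factor only. This is where the randomness of the $J_\alpha$ is used. Related uses of discriminants and Cartan's lemma are due to Dietlein and Elgart \cite{DE}; see also \cite{DRH}. When clusters merge, their numbers of low levels multiply. But the same sum also bounds the number of low levels, and this allows the recursion to close.

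Finally, the cooling inequality and the Gibbs variational principle show that the region between the puddles is almost free of excitations. Such a region does not transmit signals at thermal frequencies.

\section{A normal form away from the active sites}\label{sec:normal}

This section is deterministic. Fix the disorder, a hierarchy, and a set $\Omega$ that is a union of blocks of $\Pc_{k_*}$ for some $k_*$. We consider generations $k\le k_*$, and we intersect all balls and all sets $S_k$ with $\Omega$. Let $\theta\le\frac14$ be the absolute constant of Proposition \ref{pro:harnack}.

\subsection{Definitions}
Let $\vac$ be the unit vector annihilated by all $a_x$. For $X\subset\Omega$ put
\[
N_X=\sum_{x\in X}n_x,\qquad P_X=\prod_{x\in X}(1-n_x),\qquad Q_X=1-P_X\le N_X,
\]
and let $\Hc_X$ be the range of $P_{\Omega\setminus X}$. We identify an operator supported in $X$ with its restriction to $\Hc_X$. An observable $O$ is \emph{silent} if $O\vac=O^*\vac=0$. If $O$ is silent and supported in $X$, then
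\begin{equation}\label{eq:silent}
O=Q_XOQ_X,\qquad|\av{\psi,O\psi}|\le\|O\|\av{\psi,Q_X\psi}.
\end{equation}
For an even vector $u\in\Hc_X$, let $[u]$ be the observable supported in $X$ that acts on $\Hc_X$ as $|u\rangle\langle0|$. Every observable supported in $X$ splits as
\begin{equation}\label{eq:split}
O=\langle0|O\vac+O^{\rm sil}+[w]+[\tilde w]^*,\qquad w=Q_XO\vac,\quad\tilde w=Q_XO^*\vac,
\end{equation}
with $O^{\rm sil}$ silent. This splitting is linear in $O$ and respects adjoints.

The operation that \emph{resets} a set $Y$ to the vacuum acts on observables by
\[
\Rc_YO=\sum_{\sigma\subset Y}\mathsf a_\sigma^*\,O\,\mathsf a_\sigma,\qquad\mathsf a_\sigma=P_Y\prod_{y\in\sigma}a_y .
\]
Here $\mathsf a_\sigma^*\mathsf a_\sigma$ projects on the occupation pattern $\sigma$ in $Y$. If $O$ is supported in $X$, then $\Rc_YO$ is supported in $X\setminus Y$ and $P_YOP_Y=(\Rc_YO)P_Y$. The map $\Rc_Y$ preserves silence and fixes the observables supported outside $Y$. We write $O^Z=\Rc_{\Omega\setminus Z}O$. This is the compression of $O$ to $\Hc_Z$.

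An index $\alpha$ with $X_\alpha\subset\Omega$ is \emph{frozen} at generation $k$ if $X_\alpha$ lies in one block of $\Pc_k$. Otherwise it is \emph{free}. Let $\Jc_k$ be the set of complex vectors $J'$ with $J'_\alpha=J_\alpha$ for frozen $\alpha$ and $|J'_\alpha|<4$ for free $\alpha$. Then $J\in\Jc_{k+1}\subset\Jc_k$. Let $H(J')$ be $H_\Omega$ with $J$ replaced by $J'$.

Let $\ell\ge r$ be an integer and $K\ge2$. A \emph{normal form of generation $k$ with parameters $(\ell,\eta,K)$} is an identity
\begin{equation}\label{eq:normal}
\Theta(H(J'))=c+F+\sum_{x\in\Omega}V_x,\qquad F=\sum_{X}F_X,\qquad J'\in\Jc_k,
\end{equation}
with the following three properties.
\begin{enumerate}
\item[(N1)] $\Theta$ is the conjugation by an invertible homogeneous operator. That operator, the scalar $c$, and the observables $F_X,V_x$ are holomorphic in $J'$. For real $J'$ they are respectively unitary, real, and self-adjoint. The maps $\Theta^{\pm1}$ enlarge supports by a distance at most $\ell$.
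\item[(N2)] $F_X$ is silent and supported in $X$, with $\diam X\le2\ell$. It depends only on the $J'_\alpha$ with $x_\alpha\in B(X,\ell)$, and $\sum_{X\ni x}\sup_{J'}\|F_X\|\le K$ for each $x$. The term $V_x$ is supported in $B(x,\ell)$ and depends only on the $J'_\alpha$ with $x_\alpha\in B(x,\ell)$. One has $\|V_x\|\le K$, and $\|V_x\|\le\eta$ if $\dist(x,S_k)>\ell$.
\item[(N3)] Let $b_X=\sup_{J',J''\in\Jc_k}\|F_X(J')-F_X(J'')\|$ and
\[
D_Y=F(J)-\Rc_YF(J)-\theta^{-1}\sum_{X\cap Y\ne\emptyset}b_XQ_X .
\]
If $\dist(x,S_k)>\ell$, there are $c_{x,Y}\ge0$ with $\sum_Yc_{x,Y}\le K$ such that
\begin{equation}\label{eq:cool}
n_x\le\sum_{Y\subset B(x,\ell)}c_{x,Y}D_Y+\eta^{1/2}N_{B(x,\ell)} .
\end{equation}
\end{enumerate}
We call \eqref{eq:cool} the cooling inequality. The operator $D_Y$ is the energy released by resetting $Y$, minus an allowance for changes of the free couplings.

\subsection{The two steps of the iteration}
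The next two lemmas hold for a large integer $M=M(d,r)\ge r$, under the hypothesis
\begin{equation}\label{eq:small}
\eta\le\big(\delta_{k+1}/(K\ell)\big)^M .
\end{equation}
In this section $s\lesssim s'$ means $s\le(K\ell)^Cs'$, where $C=C(d,r)$ does not depend on $M$, and $\mathcal O(s)$ denotes a quantity of norm $\lesssim s$. We choose $M$ last, so that \eqref{eq:small} gives $(K\ell)^C/\delta_{k+1}\le\eta^{-1/100}$ for each $C$ that occurs.

\begin{Le}\label{le:newton}
A normal form of generation $k$ with parameters $(\ell,\eta,K)$ satisfying \eqref{eq:small} yields one of generation $k$ with parameters $(M\ell,\eta^{6/5},2K)$.
\end{Le}

\begin{proof}
Call $x$ \emph{regular} if $\dist(x,S_k)>20\ell$. Fix a regular $x$ and $J'\in\Jc_k$. Write $F=F(J')$ and $Z=B(x,10\ell)$. By \eqref{eq:silent} and $0\le\Rc_YQ_X\le Q_X$,
\begin{equation}\label{eq:Dupper}
D_Y\le\re(F-\Rc_YF)-\sum_{X\cap Y\ne\emptyset}b_XQ_X .
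\end{equation}

\emph{A local gap.} The operator $F^Z$ preserves the orthogonal complement $\Hc_Z'$ of $\vac$ in $\Hc_Z$. Let $\mu$ be the lowest eigenvalue of $\re F^Z$ on $\Hc_Z'$, with unit eigenvector $\psi$. The operators $\mathsf a_\sigma$ preserve $\Hc_Z$, so $\re\av{\psi,(\Rc_YF)\psi}\ge\min(\mu,0)$. Hence $\av{\psi,D_Y\psi}\le\max(\mu,0)$ for all $Y$. Summing \eqref{eq:cool} over the sites of $Z$ gives
\[
(1-\eta^{1/2}\#Z)\av{\psi,N_Z\psi}\le K\,\#Z\,\max(\mu,0).
\]
Since $\av{\psi,N_Z\psi}\ge1$, we get $\mu\ge(2K\#Z)^{-1}$. In particular $\re F^Z\ge0$.

\emph{The homological equation.} Let $v=Q_ZV_x\vac$, and let $u\in\Hc_Z'$ solve $F^Zu=v$. Then $\|u\|\lesssim\eta$. Let $Y$ be disjoint from $B(x,\ell)$, and write $P=P_Y$, $Q=Q_Y$. We have $\av{Qu,Fu}=\av{Qu,v}=0$. Keeping only the term $\sigma=\emptyset$ in $\Rc_Y$ gives $\re\av{u,(\Rc_YF)u}\ge\re\av{Pu,FPu}$. Therefore
\begin{align*}
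\re\av{u,(F-\Rc_YF)u}&\le\re\av{Pu,FQu}=\re\av{Qu,(F^*-F)Pu}-\re\av{Qu,FQu}\\
&\le\sum_{X\cap Y\ne\emptyset}2b_X\|Q_XQu\|\,\|Q_XPu\|\le\sum_{X\cap Y\ne\emptyset}b_X\av{u,Q_Xu}.
\end{align*}
We used that $\|F_X^*-F_X\|\le2b_X$, because $F_X(J)$ is self-adjoint. By \eqref{eq:Dupper}, $\av{u,D_Yu}\le0$. So \eqref{eq:cool} gives $\|n_yu\|\lesssim\eta^{5/4}$ for $y\in Z\setminus B(x,2\ell)$. Only the terms $F_X$ that meet both $Z$ and its complement contribute to $Fu-v=Q_{\Omega\setminus Z}Fu$. They are silent and supported outside $B(x,2\ell)$, and hence $Fu-v=\mathcal O(\eta^{5/4})$.

Define $\tilde u$ in the same way from $F^*$ and $V_x^*$. It obeys the same bounds. Put $G_x=[u]-[\tilde u]^*$, supported in $Z$. This observable is holomorphic in $J'$, anti-self-adjoint for real $J'$, and $\mathcal O(\eta)$. The observable $O_x=V_x+[G_x,F]$ is supported in $B(x,12\ell)$, is $\mathcal O(\eta)$, and satisfies
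\[
O_x\vac=V_x\vac-Fu,\qquad O_x^*\vac=V_x^*\vac-F^*\tilde u .
\]
By \eqref{eq:split}, $O_x$ is a scalar, plus $O_x^{\rm sil}=\mathcal O(\eta)$, plus a term $\mathcal O(\eta^{5/4})$.

\emph{The conjugation.} Tile $\Z^d$ by cubes of side $\ell$. For each cube $\square$, let $G_\square$ be the sum of the $G_x$ over its regular sites. Color the cubes with $22^d$ colors so that the $G_\square$ of one color have disjoint supports. Let $U$ be the product of the $e^{G_\square}$, taken color by color. Conjugation by $U^{\pm1}$ enlarges supports by at most $C\ell$. If the support of $O$ has diameter at most $2\ell$, only boundedly many factors act on it, and
\[
UOU^{-1}=O+\sum_x[G_x,O]+\mathcal O(\eta^2)\|O\| .
\]
Consequently
\[
U\Big(F+\sum_xV_x\Big)U^{-1}=F+\sum_{x\text{ regular}}O_x+\sum_{x\text{ not regular}}UV_xU^{-1}+\sum_xV_x'',
\]
where $V''_x=\mathcal O(\eta^2)$ is supported in $B(x,C\ell)$. We add the $O_x^{\rm sil}$ to $F$ and the scalars to $c$. The remaining terms are the new $V_x$. Each new term is built from old terms within distance $C\ell$, so (N1) and (N2) hold with the new parameters.

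Let $D_Y'$ be the new operators in (N3). For $Y\subset B(x,\ell)$, \eqref{eq:silent} gives $D_Y-D'_Y\lesssim\eta N_{B(x,C\ell)}$. Thus, for $\dist(x,S_k)>\ell$,
\[
n_x\le\sum_Yc_{x,Y}D'_Y+2\eta^{1/2}N_{B(x,C\ell)} .
\]
If $\dist(x,S_k)>M\ell$, we apply this inequality once more to each $n_y$ on its right side. The sum of the coefficients at most doubles, and the last term becomes at most $\eta^{3/5}N_{B(x,M\ell)}$. This proves (N3).
\end{proof}

\begin{Le}\label{le:resolve}
Let $k<k_*$ and $L_{k+1}^{4/5}\le\ell\le L_{k+1}/100$. A normal form of generation $k$ with parameters $(\ell,\eta,K)$ satisfying \eqref{eq:small} yields one of generation $k+1$ with parameters $(M\ell,\eta^{1/5},(K\ell)^M/\delta_{k+1})$.
\end{Le}

\begin{proof}
Restrict $J'$ to $\Jc_{k+1}$. The $b_X$ can only decrease, so \eqref{eq:cool} persists. Distinct clusters of generation $k+1$ are more than $100L_{k+1}$ apart, and we treat each resolved cluster $A$ separately. Fix $z\in A$ and put
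\[
\delta=\delta_{k+1},\quad R=R(A),\quad B_j=B(z,j\ell),\quad Z=B_{20},\quad\Gamma=B_{22}\setminus B_{18}.
\]
Then $A\subset B_1$ and $B_{100}\subset R$. The terms of \eqref{eq:normal} that meet $B_{30}$ depend only on frozen couplings. So they are self-adjoint and independent of $J'$, and $b_X=0$ for them.

Let $V^A=\sum_{x\in B_2}V_x$, which is supported in $B_3$. The other $V_x$ that meet $B_{30}$ have norm at most $\eta$. Let $h=F^Z+V^A$. Let $\mu_0\le\mu_1$ be its two lowest eigenvalues, with orthonormal eigenvectors $\varphi_0,\varphi_1\in\Hc_Z$ of definite parity. Finally, let $\Delta=F-\Rc_ZF-F^Z$. Only the $F_X$ that meet both $Z$ and its complement contribute to $\Delta$. Hence
\begin{equation}\label{eq:Delta}
\|\Delta\|\lesssim1,\qquad\pm\Delta\lesssim N_\Gamma,\qquad P_{\Gamma\setminus Z}\,\Delta\,P_{\Gamma\setminus Z}=0 .
\end{equation}

\emph{The gap of $h$.} Choose $J'$ with all free couplings equal to zero. Then $H(J')$ is the sum of the Hamiltonians of the blocks of $\Pc_{k+1}$ in $\Omega$. Let $\psi$ be a ground state of $\Theta(H(J'))$. A reset cannot lower its energy, so $\av{\psi,D_Y\psi}\lesssim\eta$ for $Y\subset B(\Gamma,\ell)$. By \eqref{eq:cool}, $\av{\psi,N_\Gamma\psi}\lesssim\eta^{1/2}$.

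For $i=0,1$, form a mixed state $\varrho_i$ from $\psi$ by resetting $Z$ and then applying a homogeneous unitary, supported in $Z$, that maps $\vac$ to $\varphi_i$. This does not change the expectation of any observable supported outside $Z$, such as $\Rc_ZF$ or $N_{\Gamma\setminus Z}$. By \eqref{eq:Delta} and the Cauchy--Schwarz inequality, $\Delta$ has expectation $\mathcal O(\eta^{1/4})$ in $\psi$ and in $\varrho_i$. So the energy of $\varrho_i$ exceeds that of $\psi$ by
\[
\mu_i-\av{\psi,h\psi}+\mathcal O(\eta^{1/4})\le\mu_1-\mu_0+\mathcal O(\eta^{1/4}).
\]
Now undo $\Theta$. The two operations then act inside $B_{21}\subset R$, so they change only the energy of $H_R$. A projection supported in $R$, namely the image under $\Theta^{-1}$ of $|\varphi_0\rangle\langle\varphi_0|$, has expectation $1$ in the first state and $0$ in the second. The restrictions of the two states to $R$ are therefore orthogonal. One of them gives weight at most $\frac12$ to the ground state of $H_R$, and by \eqref{eq:resolved} its excess energy is at least $\delta/2$. We conclude that $\mu_1-\mu_0\ge\delta/3$.

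\emph{The conjugation.} If $Y$ misses $B_3$, then $\av{\varphi_0,D_Y\varphi_0}\le0$, because $\varphi_0$ minimizes $F(J)+V^A$ on $\Hc_Z$. By \eqref{eq:cool}, $\|n_y\varphi_0\|\lesssim\eta^{1/4}$ for $y\in Z\setminus B_4$. Hence there is a unit vector $\varphi\in\Hc_{B_4}$ of definite parity with $\varphi-\varphi_0=\mathcal O(\eta^{1/4})$. Choose a homogeneous unitary $U$ supported in $B_4$ with $U\vac=\varphi$. The observable $O=U^*(F+V^A)U-F$ is self-adjoint, independent of $J'$, supported in $B_6$, and $\mathcal O(1)$. Moreover
\[
O\vac=U^*h\varphi=\mu_0\vac+\mathcal O(\eta^{1/4}).
\]
By \eqref{eq:split}, $O=\mu_0+O^{\rm sil}+\mathcal O(\eta^{1/4})$. We conjugate \eqref{eq:normal} by $U^*$ and set $F'=F+O^{\rm sil}$. The terms $V_x$, $x\in B_2$, are replaced by the single remainder $\mathcal O(\eta^{1/4})$. The other $V_x$ keep their norms. This gives (N1) and (N2).

\emph{Cooling.} We have $(F')^Z=U^*hU-\mu_0+\mathcal O(\eta^{1/4})$. So the second eigenvalue of $(F')^Z$ is at least $\delta/4$, while $\vac$ is an eigenvector with eigenvalue $0$. Together with \eqref{eq:Delta}, this gives, for $x\in Z$,
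\[
\tfrac\delta4\,n_x\le\tfrac\delta4\,Q_Z\le(F')^Z\le D'_Z+(K\ell)^CN_\Gamma .
\]
For sites outside $B_7$ the inequality \eqref{eq:cool} is unaffected by the new term. Inserting it for the sites of $\Gamma$ proves (N3) for $x\in Z$. For the remaining sites, (N3) is inherited.
\end{proof}

\subsection{The iteration}
Define $b\in(0,\frac12)$ by $M^{5b/2}=6/5$, and put
\[
a_0=b/2,\qquad\eta_k=(4r\varepsilon)^{L_k^b}.
\]
Let $a\le a_0$ and let $C_0\ge d+1$ be any fixed constant. Taking $L_1$ large, then $g$ small, then $\varepsilon$ small, we have for all $k\ge0$
\begin{equation}\label{eq:constants}
\delta_{k+1}\le\delta_k^{4M},\qquad(2^kL_{k+1})^{C_0}\le\delta_k^{-1},\qquad\eta_k\le\delta_{k+1}^{2M}.
\end{equation}

\begin{Pro}\label{pro:normal}
For each $k\le k_*$ there is a normal form of generation $k$ with parameters $(\ell,\eta_k,\delta_k^{-2})$, where $\ell\le M^2L_k^{4/5}$. In particular, $\ell\le L_k/10$ if $k\ge1$.
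\end{Pro}

\begin{proof}
For $k=0$, conjugate by the product of the $a_x+a_x^*$ over the sites with $\omega_x<0$. Take $\ell=r$, $F_{\{x\}}=|\omega_x|n_x$, and $V_x=\varepsilon\sum_{x_\alpha=x}J'_\alpha\Theta(W_\alpha)$. Then $\|V_x\|\le\eta_0$ for all $x$. Since $D_{\{x\}}=|\omega_x|n_x$, (N3) holds.

Given the normal form of generation $k$, apply Lemma \ref{le:newton} until $\ell\ge L_{k+1}^{4/5}$ for the first time, and then apply Lemma \ref{le:resolve}. Before each of these steps, $\ell\le L_{k+1}/100$ and $K\le\delta_k^{-2}\ell$. So $K\ell\le\delta_k^{-4}$, and \eqref{eq:small} follows from \eqref{eq:constants}. The final value of $K$ is at most $\delta_k^{-4M}/\delta_{k+1}\le\delta_{k+1}^{-2}$. If Lemma \ref{le:newton} was used $n$ times, then $M^{n+2}\ge(L_{k+1}/L_k)^{4/5}$. Thus $|\log\eta|$ has been multiplied by
\[
\tfrac15\big(\tfrac65\big)^n\ge\tfrac18(L_{k+1}/L_k)^{2b}\ge(L_{k+1}/L_k)^b .
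\]
A normal form remains one when $\eta$ and $K$ are increased, so the induction is complete.
\end{proof}

The normal form shows that the free couplings are a relatively bounded perturbation of the decoupled blocks. For $|s|<4$, let $J^s\in\Jc_k$ be obtained from $J$ by multiplying the free couplings by $s$.

\begin{Cor}\label{cor:relative}
There is a holomorphic matrix function $\sH(s)$, $|s|<4$, with the following properties. For real $s$, it is unitarily equivalent to $H(J^s)$ plus a real scalar. The lowest eigenvalue of $\sH(0)$ is $0$. For all $s$ and $\psi$,
\begin{equation}\label{eq:relative}
|\av{\psi,(\sH(s)-\sH(0))\psi}|\le2\theta\av{\psi,(\sH(0)+\delta_k^3\,\#\Omega)\psi}.
\end{equation}
\end{Cor}

\begin{proof}
Let $\sH(s)$ be $F+\sum_xV_x$ evaluated at $J^s$, minus the lowest eigenvalue of that operator at $s=0$. For $k=0$ we have $\|\sH(s)-\sH(0)\|\le\eta_0\#\Omega$, which suffices.

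Let $k\ge1$. A free index satisfies $\dist(x_\alpha,S_k)>L_k-r$. So every term that depends on $J'$ lies at distance more than $4\ell$ from $S_k$. Put $N^b=\sum_Xb_XQ_X$. The left side of \eqref{eq:relative} is then at most $\av{\psi,(N^b+2\eta_k\#\Omega)\psi}$.

Let $\psi_0$ be a unit ground state of $\sH'=\sH(0)-(2\theta)^{-1}N^b$. Suppose that $y\in X$ with $b_X\ne0$, and that $Y\subset B(y,\ell)$. Since $2+(2\theta)^{-1}\le\theta^{-1}$, we have $D_Y\le\sH'-\Rc_Y\sH'+\mathcal O(\eta_k)$. Hence $\av{\psi_0,D_Y\psi_0}\lesssim\eta_k$, and \eqref{eq:cool} gives $\av{\psi_0,n_y\psi_0}\lesssim\eta_k^{1/2}$. Thus $\av{\psi_0,N^b\psi_0}\lesssim\eta_k^{1/2}\#\Omega$. As $\sH(0)\ge0$, the lowest eigenvalue of $\sH'$ is at least $-\eta_k^{1/3}\#\Omega$. In other words, $N^b\le2\theta(\sH(0)+\eta_k^{1/3}\#\Omega)$. Now \eqref{eq:relative} follows from \eqref{eq:constants}.
\end{proof}

\section{The proof of Theorem \ref{thr:3}}\label{sec:count}

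Put $m=24d/a$. In this section the constants $C$ and $C_*$ depend only on $d,r,C_{\rm TV},a$. For a self-adjoint matrix $H$, let $0=e_0\le e_1\le\cdots$ be its eigenvalues minus the lowest one. With $\Lc(u)=1+\log_+(1/|u|)$, define
\begin{gather*}
\Zc_\gamma(H)=\sum_ie^{-\gamma e_i},\qquad\Phi_\gamma(H,t)=\sum_{i\ne j}e^{-\gamma(e_i+e_j)}\Lc(e_i-e_j-t),\\
\Psi_T(H,t)=\sum_{i\ne j,\ e_i,e_j\le T}\Lc(e_i-e_j-t).
\end{gather*}
The function $\Phi$ controls both the gap and the number of low levels. For $0<\delta<1$ and $\gamma\ge2/\delta$,
\begin{gather}
\gap(H)<\delta\quad\Longrightarrow\quad\Phi_{1/\delta}(H,0)\ge\tfrac12|\log\delta|,\label{eq:gapPhi}\\
\Zc_\gamma(H)^2\le C\big(1+\Phi_{1/\delta}(H,0)/|\log\delta|\big).\label{eq:ZPhi}
\end{gather}
The first statement comes from the pairs $(0,1)$ and $(1,0)$. For the second, let $N_n$ count the $e_i$ in $[n\delta,(n+1)\delta)$. Then $N_n(N_n-1)e^{-2(n+1)}|\log\delta|\le\Phi_{1/\delta}(H,0)$, and $\Zc_\gamma\le\sum_ne^{-2n}N_n$.

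\subsection{The choice of the hierarchy}
Suppose that $S_0,\dots,S_k$ have been defined. Let $\Fc_k$ be the finite $\sigma$-algebra they generate, and let $\|\cdot\|_k$ be the conditional $L^m$ norm given $\Fc_k$. The clusters $A$ of generation $k+1$ and their blocks are $\Fc_k$-measurable. For such a cluster put
\[
\phi(A)=|\log\delta_{k+1}|^{-1}\sup_{t\in\R}\big\|\Phi_{1/\delta_{k+1}}(H_{R(A)},t)\big\|_k .
\]
We declare $A$ resolved if and only if it satisfies \eqref{eq:resolved} for generation $k+1$ and $\phi(A)\le\frac14$. This defines $S_{k+1}$. Let $\phi'(A)$ be defined like $\phi(A)$, with $\|\cdot\|_{k+1}$ in place of $\|\cdot\|_k$. For a cluster $A=\{x\}$ of generation $0$, let $R(A)=A$ and $\phi'(A)=|\log g|^{-1}\sup_t\|\Phi_{1/g}(H_A,t)\|_0$.

An atom of $\Fc_k$ is described by prescribing which $|\omega_x|$ are below $g$, and whether $\gap(H_R)\ge\delta_j$ for certain $j\le k$ and certain sets $R$. Each of these sets lies in a block of $\Pc_k$. We therefore have the following property.
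\begin{enumerate}
\item[(I)] Given $\Fc_k$, the operators $H_R$, $R\in\Pc_k$, and the couplings that are free at generation $k$ are independent. The free couplings keep their original laws.
\end{enumerate}
Let $A$ be a cluster of generation $k+1$. By \eqref{eq:gapPhi} and Markov's inequality, the conditional probability that $\gap(H_{R(A)})<\delta_{k+1}$ is at most $(2\phi(A))^m$. Hence
\begin{equation}\label{eq:active}
\pro(A\text{ is active}\mid\Fc_k)\le\car\{\diam A>L_{k+1}^{4/5}\}+(4\phi(A))^m .
\end{equation}
By (I), passing from $\Fc_k$ to $\Fc_{k+1}$ changes the law of $H_{R(A)}$ only by conditioning on the status of $A$. So if $\mathcal E$ is either of the events that $A$ is active or that $A$ is resolved, then on $\mathcal E$
\begin{equation}\label{eq:posterior}
\pro(\mathcal E\mid\Fc_k)\,\phi'(A)^m\le\phi(A)^m .
\end{equation}
A resolved cluster had conditional probability at least $\frac12$ of being resolved. It thus satisfies $\phi'(A)\le1$.

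\subsection{From one generation to the next}

\begin{Le}\label{le:step}
Let $\zeta=2^{-k-3}$. Let $A$ be a cluster of generation $k+1$, and let $A_1,\dots,A_n$ be the active clusters of generation $k$ of which it is the union. Then
\[
\phi(A)^m\le L_{k+1}^{-6d}\,e^{\zeta\#A}\prod_{i=1}^nC_*\big(1+\phi'(A_i)\big)^m ,
\]
with a constant $C_*\ge1$.
\end{Le}

\begin{proof}
Put $\Omega=R(A)$ and $\gamma=\delta_k^{-2}$. Let $H^0$ be the sum of the $H_R$ over the blocks $R\in\Pc_k$ contained in $\Omega$. We condition on $\Fc_k$ throughout.

\emph{Restoring the free couplings.} Fix all variables except the free couplings in $\Omega$, of which there are at most $r\#\Omega$. This fixes $H^0$. Let $T\ge T_0:=\delta_k^3\#\Omega$ and $t\in\R$, and set
\[
\Upsilon=(1+T)\big(\Psi_{10T}(H^0,t)+\Psi_{10T}(H^0,0)\big).
\]
For every value of the free couplings, Corollary \ref{cor:relative} and Proposition \ref{pro:harnack} show that the set of $s\in[\frac12,1]$ with $\Psi_T(H(J^s),t)>y\Upsilon$ has measure at most $Ce^{-y/C}$. By (A2), the laws of $J^s$ and $J$ differ by at most $C(1-s)\#\Omega$ in total variation. Averaging over $s\in[1-\kappa,1]$, with $\kappa\le\frac12$, gives
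\[
\pro\big(\Psi_T(H_\Omega,t)>y\Upsilon\big)\le C\kappa^{-1}e^{-y/C}+C\kappa\,\#\Omega .
\]
Take $\kappa=\frac12e^{-y/2C}$. It follows that the $L^m$ norm of $\Psi_T(H_\Omega,t)$ in the free couplings is at most $C\log(2\#\Omega)\Upsilon$.

Let $T_l=T_0+l/\gamma$. Since $1/\delta_{k+1}\ge30\gamma$,
\[
\Phi_{1/\delta_{k+1}}\le\sum_{l\ge1}e^{-30(l-1)}\Psi_{T_l},\qquad(1+T_l)\Psi_{10T_l}\le e^{21\gamma T_l}\Phi_\gamma .
\]
We sum over $l$ and then integrate the remaining variables. This yields
\begin{equation}\label{eq:couple}
\sup_t\|\Phi_{1/\delta_{k+1}}(H_\Omega,t)\|_k\le C\log(2\#\Omega)\,e^{21\delta_k\#\Omega}\sup_t\|\Phi_\gamma(H^0,t)\|_k .
\end{equation}

\emph{The decoupled system.} The levels of $H^0$ are sums of levels of the blocks. Two distinct multi-indices differ in at least one block $R$, and the other blocks only shift the value of $t$ seen by $R$. We condition on the other blocks and use Minkowski's inequality and (I). This gives
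\begin{equation}\label{eq:product}
\sup_t\|\Phi_\gamma(H^0,t)\|_k\le\sum_R\ \sup_t\|\Phi_\gamma(H_R,t)\|_k\prod_{R'\ne R}\|\Zc_\gamma(H_{R'})^2\|_k .
\end{equation}
For $R=R(A_i)$, the inequality $\gamma\ge2/\delta_k$ and \eqref{eq:ZPhi} give
\[
\sup_t\|\Phi_\gamma(H_R,t)\|_k\le|\log\delta_k|\,\phi'(A_i),\qquad\|\Zc_\gamma(H_R)^2\|_k\le C(1+\phi'(A_i)).
\]
Any other block $R$ is either a point outside $S_0$, in which case we set $j=0$, or the block of a cluster resolved at a generation $j\le k$. Its conditional law has not changed since generation $j$. So $\gap(H_R)\ge\delta_j\ge\delta_k$ and $\sup_t\|\Phi_{1/\delta_j}(H_R,t)\|_k\le C|\log\delta_j|$. (For $j=0$ this holds because $\omega_x$ has a bounded density.) By \eqref{eq:constants},
\[
\sup_t\|\Phi_\gamma(H_R,t)\|_k\le Ce^{1-1/\delta_k}|\log\delta_k|\le\delta_k,\qquad\Zc_\gamma(H_R)\le1+2^{(6L_k)^d}e^{-1/\delta_k}\le1+\delta_k .
\]
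The right side of \eqref{eq:product} is therefore at most $|\log\delta_k|\,e^{3\delta_k\#\Omega}\prod_iC(1+\phi'(A_i))$. With \eqref{eq:couple}, we obtain
\[
\phi(A)\le\Big(\frac{L_k}{L_{k+1}}\Big)^a\log(2\#\Omega)\,e^{24\delta_k\#\Omega}\prod_{i=1}^nC\big(1+\phi'(A_i)\big).
\]

Now $\#\Omega\le(5L_{k+1})^d\#A$. Hence $24\delta_k\#\Omega\le\zeta\#A/2m$ by \eqref{eq:constants}, and
\[
\log(2\#\Omega)\le C2^k(\log L_{k+1})\,e^{\zeta\#A/2m}\le L_{k+1}^{a/12}e^{\zeta\#A/2m}
\]
for $L_1$ large. Finally, $L_k/L_{k+1}\le L_{k+1}^{-1/3}$ and $am/4=6d$. The lemma follows.
\end{proof}

\subsection{Counting the active clusters}
For $A\subset\Lambda$, let $w_k(A)=(1+\phi'(A))^m$ if $A$ is an active cluster of generation $k$, and $w_k(A)=0$ otherwise. By \eqref{eq:active}, \eqref{eq:posterior} and Lemma \ref{le:step},
\begin{equation}\label{eq:wrec}
\esp(w_{k+1}(A)\mid\Fc_k)\le\chi_k(A)\sum_{\{A_i\}}\prod_iC_*w_k(A_i).
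\end{equation}
The sum runs over the partitions of $A$. The factor $\chi_k(A)$ is zero unless $A$ is connected at distance $100L_{k+1}$, and in that case
\[
\chi_k(A)=Ce^{\zeta\#A}\big(L_{k+1}^{-6d}+\car\{\diam A>L_{k+1}^{4/5}\}\big).
\]
Define nonrandom numbers by
\[
z_0(A)=\esp\,w_0(A),\qquad z_{k+1}(A)=\chi_k(A)\sum_{\{A_i\}}\prod_iC_*z_k(A_i).
\]
For pairwise disjoint sets $A^1,\dots,A^l$, the variables $w_0(A^j)$ are independent. By (I), the variables $w_{k+1}(A^j)$ are conditionally independent given $\Fc_k$. Induction and \eqref{eq:wrec} then give $\esp\prod_jw_k(A^j)\le\prod_jz_k(A^j)$ for all $k$.

Since $w_k\ge1$ on active clusters, and $L_{k+1}^{-4d}=L_k^{-6d}$ for $k\ge1$, it suffices to prove that
\begin{equation}\label{eq:zbar}
\bar z_k:=\max_x\sum_{A\ni x}z_k(A)\,e^{(1+2^{-k})\#A}\le L_{k+1}^{-4d}\qquad(k\ge0).
\end{equation}
For $k=0$ only single points contribute. By the Cauchy--Schwarz inequality,
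\[
z_0(\{x\})\le C\sup_t\esp\big(\car\{|\omega_x|<g\}\,\Lc(\omega_x-t)^m\big)\le Cg^{1/2}.
\]
So \eqref{eq:zbar} holds for $k=0$ if $g$ is small.

Assume \eqref{eq:zbar} for $k$, and put $u(A)=C_*z_k(A)e^{(1+2^{-k}-3\zeta)\#A}$. Since $2^{-k-1}=4\zeta$, the sum defining $\bar z_{k+1}$ equals
\[
C\sum_{\{A_i\}}\big(L_{k+1}^{-6d}+\car\{\diam\textstyle\bigcup_iA_i>L_{k+1}^{4/5}\}\big)\prod_iu(A_i).
\]
Here $\{A_i\}$ runs over the connected families of disjoint sets, one of which contains $x$. Two sets are adjacent, $A\sim A'$, if their distance is at most $100L_{k+1}$.

Consider first the families with one member $A$. The indicator contributes only if $k\ge1$. In that case $A$ is connected at distance $100L_k$ and has diameter above $L_k^{6/5}$. So $\#A\ge L_k^{1/5}/100$, and $e^{-\zeta\#A}\le L_{k+1}^{-6d}$ for $L_1$ large. These families thus contribute at most $CL_{k+1}^{-6d}\bar z_k$.

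For the other families we use the standard tree bound, as in \cite{KP}. Let $\lambda=(201L_{k+1})^dC_*\bar z_k$. Then $\lambda\le\zeta$ and $\sum_{A'\sim A}u(A')e^{\zeta\#A'}\le\lambda\#A$. Let $t_l(A)$ be the sum of $\prod_{A'\ne A}u(A')$ over the connected families that contain $A$ and lie within $l$ adjacency steps of it. Choosing a spanning tree gives
\[
t_{l+1}(A)\le\exp\Big(\sum_{A'\sim A}u(A')\,t_l(A')\Big).
\]
By induction, $t_l(A)\le e^{\lambda\#A}$ for all $l$. The families with at least two members therefore contribute at most
\[
C\sum_{A\ni x}u(A)\big(e^{\lambda\#A}-1\big)\le\frac{C\lambda}{\zeta}\sum_{A\ni x}u(A)e^{2\zeta\#A}\le C2^kL_{k+1}^d\bar z_k^2 .
\]
Altogether $\bar z_{k+1}\le C2^kL_{k+1}^{-7d}\le L_{k+1}^{-6d}=L_{k+2}^{-4d}$ for $L_1$ large. This proves \eqref{eq:zbar} and Theorem \ref{thr:3}.\qed

\section{The proofs of Theorem \ref{thr:1} and Theorem \ref{thr:2}}\label{sec:transport}

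We use the Lieb--Robinson bound \cite{LR} in the following standard form; see \cite{NSY} for fermions. There are $C,c,v>0$, depending only on $d$ and $r$, such that for every observable $O$ supported in $B(x,r)$ and every $\rho\ge r$,
\begin{equation}\label{eq:LR}
\big\|O(t)-e^{itH_{B(x,\rho)}}Oe^{-itH_{B(x,\rho)}}\big\|\le C\|O\|e^{v|t|-c\rho}.
\end{equation}

\subsection{The proof of Theorem \ref{thr:2}}
Take $a=b/(2p+2)$ and the hierarchy of Theorem \ref{thr:3}. Let $k$ be the largest integer with $\delta_k^{-6}\le\beta$. For $\beta$ large, $k\ge1$ and
\begin{equation}\label{eq:kbeta}
L_k^a\le\log\beta\le6|\log g|L_k^{3a/2}\le L_k^{2a}.
\end{equation}
Thus $L_{k+1}$ is at most a power of $\log\beta$, while $L_k^b\ge(\log\beta)^{p+1}$.

We apply Proposition \ref{pro:normal} with $\Omega=\Lambda$ and $J'=J$. Then $\Theta$ is a unitary conjugation. In this subsection $H$ denotes $\Theta(H_\Lambda)$, and the Gibbs state and the time evolution are those of $H$.

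\begin{Le}\label{le:cold}
If $\beta$ is large and $\dist(y,S_k)\ge L_{k+1}/2$, then $\av{n_y}\le\exp(-\frac14(\log\beta)^{p+1})$.
\end{Le}

\begin{proof}
Let $\varrho'=\sum_\sigma\mathsf a_\sigma\varrho\,\mathsf a_\sigma^*$ be the state after a reset of $Y$. Write it as $\sum_\sigma\lambda_\sigma\varrho_\sigma$, where $\lambda$ is the law of the occupation pattern in $Y$ and the $\varrho_\sigma$ are states. The entropy $\mathsf S$ is concave, and it does not decrease under a projective measurement. Hence
\[
\mathsf S(\varrho)\le\mathsf S(\lambda)+\sum_\sigma\lambda_\sigma\mathsf S(\varrho_\sigma)\le\mathsf S(\lambda)+\mathsf S(\varrho').
\]
The Shannon entropy $\mathsf S(\lambda)$ is at most the sum of the entropies of the single occupation numbers. A Bernoulli variable of mean $u$ has entropy at most $u\log(e/u)\le\beta^{1/4}u+e^{-\beta^{1/4}}$. Since $\varrho$ minimizes the free energy,
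\[
\av{H-\Rc_YH}\le\beta^{-1}\big(\mathsf S(\varrho)-\mathsf S(\varrho')\big)\le\beta^{-3/4}\av{N_Y}+\beta^{-1}e^{-\beta^{1/4}}\#Y .
\]
Let $\dist(y,S_k)>3\ell$ and $Y\subset B(y,\ell)$. Then $\av{D_Y}\le\av{H-\Rc_YH}+2\eta_k\#B(y,2\ell)$. We insert this in \eqref{eq:cool} and use $K\#B(y,2\ell)\le\delta_k^{-3}\le\beta^{1/2}$. We get
\[
\av{n_y}\le\tfrac12\max_{y'\in B(y,\ell)}\av{n_{y'}}+e^{-\beta^{1/4}}+\eta_k^{1/2}.
\]
Starting at distance $L_{k+1}/2$ from $S_k$, this inequality can be iterated at least $L_k^{1/2}$ times, because $\ell\le L_k/10$. Hence $\av{n_y}\le2^{-L_k^{1/2}}+2e^{-\beta^{1/4}}+2e^{-L_k^b/2}$. The lemma follows from \eqref{eq:kbeta}.
\end{proof}

Consider the event that every cluster of generation $k+1$ that meets $B(x,\beta^2)$ has at most $\beta$ points. A cluster with more points has diameter above $L_{k+1}$, so it is active. By \eqref{eq:count}, the event has probability at least $1-e^{-\beta/2}$. We assume that it occurs.

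Let $\Lambda_0$ be the union of $B(x,\beta^2/8)$ and of all sets $B(A,L_{k+1})$ that meet this ball, where $A$ runs over the clusters of generation $k+1$. These clusters have diameter at most $100L_{k+1}\beta$, so $\Lambda_0\subset B(x,\beta^2/4)$. For each $z\in S_k$, the ball $B(z,L_{k+1})$ is either contained in $\Lambda_0$ or disjoint from it.

Write $H=H'+H''$, where $H''$ collects the terms of \eqref{eq:normal} whose support $X$ or $B(y,\ell)$ meets both $\Lambda_0$ and its complement. These supports are at distance at least $L_{k+1}/2$ from $S_k$. Let $\xi=\varrho^{1/2}$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. By \eqref{eq:silent}, $\|F_X\xi\|_2\le\|F_X\|\av{N_X}^{1/2}$. So Lemma \ref{le:cold} and (N2) give
\begin{equation}\label{eq:cut}
\|H''\xi\|_2=\|\xi H''\|_2\le\varsigma:=\exp\big(-\tfrac1{10}(\log\beta)^{p+1}\big).
\end{equation}

Let $\|O\|=\|O'\|=1$, and keep the same letters for the images of $O$ and $O'$ under $\Theta$. Then $O'$ is supported outside $\Lambda_0$. By \eqref{eq:LR} with $\rho=\beta^2/16$, the observable $\overline O$ is within $e^{-\beta}$ of one supported in $\Lambda_0$. The dynamics of $H'$ does not couple $\Lambda_0$ to its complement. So $O_t:=e^{itH'}\overline Oe^{-itH'}$ satisfies
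\begin{equation}\label{eq:decoupled}
\|[O_t,O']\|\le2e^{-\beta}.
\end{equation}

It remains to compare $O_t$ with $\overline O(t)$. Shift the contour in \eqref{eq:filter} and use $|\gamma_\beta(t+i\beta/2)|\le2\gamma_\beta(t)$. This gives $\|\xi^{-1}\overline O(t)\xi\|\le2$. By \eqref{eq:cut}, we deduce $\|[H'',\overline O(t)\xi]\|_2\le3\varsigma$ for all $t$. Since $\overline O(t)\xi=e^{itH}\overline O\xi e^{-itH}$, Duhamel's formula yields
\[
\big\|\overline O(t)\xi-O_t\,e^{itH'}\xi e^{-itH'}\big\|_2\le3\varsigma|t| .
\]
The same bound holds with $O=1$. Hence $\|(\overline O(t)-O_t)\xi\|_2\le6\varsigma|t|$, and likewise for the adjoints. Together with \eqref{eq:decoupled}, this gives
\[
|\av{[\overline O(t),O']}|\le12\varsigma|t|+2e^{-\beta},
\]
which proves Theorem \ref{thr:2}.\qed

\subsection{The proof of Theorem \ref{thr:1}}
We return to the original Hamiltonian. Put $\nu_{ij}=E_i-E_j$. For a function $f$ on $\R$, let
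\[
G^f_{xy}=\sum_{E_i\ne E_j}w_{ij}\,f(\nu_{ij})\,(q_x)_{ji}(q_y)_{ij}.
\]
By (A3), $\sum_xG^f_{xy}=\sum_yG^f_{xy}=0$. This gives the usual second moment formula
\begin{equation}\label{eq:moment}
\sum_{E_i\ne E_j}w_{ij}f(\nu_{ij})|\Xi_{ij}|^2=\sum_{x,y}x_1y_1G^f_{xy}=-\frac12\sum_{x,y}(x_1-y_1)^2G_{xy}^f .
\end{equation}
We have $|I_{ij}|^2=\nu_{ij}^2|\Xi_{ij}|^2$ and
\[
\frac{\tau^2\nu^2}{1+\tau^2\nu^2}\le1-e^{-\tau^2\nu^2}\le\beta^2\nu^2+f(\nu),\qquad f(\nu):=e^{-\beta^2\nu^2}\big(1-e^{-\tau^2\nu^2}\big).
\]
For the function $\nu^2$, the kernel $G_{xy}$ equals $\av{[q_x,[H_\Lambda,q_y]]}$. It is bounded, and it vanishes for $|x-y|>3r$. By \eqref{eq:Kubo} and \eqref{eq:moment}, therefore,
\begin{equation}\label{eq:sigmaG}
\tau\,\esp\,\sigma_\Lambda(\beta,\tau)\le C\beta^2+\max_x\sum_y|x-y|^2\,\esp|G^f_{xy}| .
\end{equation}
The Fourier transform of $\gamma_\tau$ is $e^{-\tau^2\nu^2}$. Comparing matrix elements, we find
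\begin{equation}\label{eq:Gcomm}
G^f_{xy}=i\int\gamma_\tau(t)\int_0^t\av{[\overline{q_x}(s),q_y]}\,ds\,dt .
\end{equation}

Let $\tau_*=e^{(\log\beta)^p}$, so that $\beta,\tau\le\tau_*$. We split the sum in \eqref{eq:sigmaG} into three ranges.

For $|x-y|\le\beta^2$, we use $w_{ij}\le\beta(\pi_i+\pi_j)/2$ and $|f|\le1$. They give $|G^f_{xy}|\le4\beta$. This range contributes at most $C\beta^{2d+5}$.

For $\beta^2<|x-y|\le\tau_*^2$, we use \eqref{eq:Gcomm} and Theorem \ref{thr:2} with $p+1$ in place of $p$. On the exceptional event we bound the commutator by $8$. We get $\esp|G^f_{xy}|\le C\tau_*^2e^{-(\log\beta)^{p+1}}$. This range contributes at most $C\tau_*^{2d+6}e^{-(\log\beta)^{p+1}}\le1$.

For $|x-y|>\tau_*^2$, we use \eqref{eq:Gcomm} again. We apply \eqref{eq:LR} for times up to a small multiple of $|x-y|$, and the Gaussian decay of $\gamma_\beta$ and $\gamma_\tau$ for longer times. This gives $|G^f_{xy}|\le C\tau_*e^{-c'|x-y|}$ with $c'=c'(d,r)>0$. This range also contributes at most $1$.

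For $\beta$ large, the right side of \eqref{eq:sigmaG} is thus at most $\beta^{2d+6}$. This proves Theorem \ref{thr:1}.\qed

\appendix

\section{A Harnack inequality for level spacings}

Cartan's lemma applies to the discriminant of a group of eigenvalues that stays separated from the rest of the spectrum; see \cite[\S3]{DE}. In our setting eigenvalues may enter and leave any energy window. We therefore work on the Riemann surface of the eigenvalues, with a plurisubharmonic cutoff. The functions $\Psi_T$ and $\Lc$ are those of \S\ref{sec:count}.

\begin{Pro}\label{pro:harnack}
There are absolute constants $\theta\in(0,\frac14]$ and $C$ with the following property. Let $T>0$, and let $\sH(s)$, $|s|<4$, be a holomorphic matrix function that is self-adjoint for real $s$. Suppose that the lowest eigenvalue of $\sH_0=\sH(0)$ is $0$, and that for all $s$ and $\psi$
\begin{equation}\label{eq:hyp}
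|\av{\psi,(\sH(s)-\sH_0)\psi}|\le2\theta\av{\psi,(\sH_0+T)\psi}.
\end{equation}
Then, for all $t\in\R$ and $y>0$, the set of $s\in[\frac12,1]$ with
\[
\Psi_T(\sH(s),t)>y\,(1+T)\big(\Psi_{10T}(\sH_0,t)+\Psi_{10T}(\sH_0,0)\big)
\]
has Lebesgue measure at most $Ce^{-y/C}$.
\end{Pro}

\begin{proof}
Let $e_0,\dots,e_{N-1}$ be the eigenvalues of $\sH_0$ in $[0,10T]$. For real $s$, call an eigenvalue $E_i(s)$ of $\sH(s)$ \emph{low} if it is within $T$ of the lowest one. By \eqref{eq:hyp} and the min-max principle, there are at most $N$ low eigenvalues, and they lie in $(-T,2T)$. We may thus assume that $N\ge2$.

We have $\Lc(u)\le\Lc(u/T)+\log_+(1/T)$ and $\Lc(u/T)\le(1+T)\Lc(u)$. Also $N(N-1)\log_+(1/T)\le C\Psi_{10T}(\sH_0,0)$. After dividing $\sH$ and $t$ by $T$, it therefore suffices to take $T=1$ and to prove that
\begin{equation}\label{eq:average}
\frac1{|\mathcal E|}\int_{\mathcal E}\Psi_1(\sH(s),t)\,ds\le C\log\frac e{|\mathcal E|}\ \Psi_{10}(\sH_0,t)
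\end{equation}
for every Borel set $\mathcal E\subset[\frac12,1]$ of positive measure. Indeed, the proposition follows by taking for $\mathcal E$ a superlevel set of the integrand. Note that $\Psi_{10}(\sH_0,t)\ge N^2/2$. If $|t|>2$, the integrand is at most $N^2$. So let $|t|\le2$.

\emph{A reduced determinant.} Let $w=(\sH_0+1)^{-1/2}$. By \eqref{eq:hyp}, $\|w(\sH(s)-\sH_0)w\|\le4\theta$. For $|z|<8$ and $\theta$ small, the compression of $w(\sH(s)-z)w$ to the spectral subspace $\{\sH_0>10\}$ therefore has an inverse of norm at most $10$. The Schur complement of this block is an $N\times N$ matrix of norm at most $C$. Let $f(z,s)$ be its determinant times $\prod_{i<N}(e_i+1)$. Then $f$ is holomorphic for $|z|<8$, $|s|<4$, and $|f|\le C^N$. The zeros of $f(\cdot,s)$ are the eigenvalues of $\sH(s)$ in $|z|<8$, with multiplicity. Moreover $f(z,0)=\prod_{i<N}(e_i-z)$.

For $|z|<5$ let $f_t(z,s)=(f(z-t,s)-f(z,s))/t$, with $f_0=-\partial_zf$. By Cauchy's estimate, $|f_t|\le C^N$. For $e_i<5$ we have $|f_t(e_i,0)|=\prod_{j\ne i}|e_i-e_j-t|$. For real $s$, divide $f(\cdot,s)$ by the linear factors belonging to the low eigenvalues. By the maximum principle, the quotient is still bounded by $C^N$. Hence, for $E_i(s)$ low,
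\[
|f_t(E_i(s),s)|\le C^N\prod_{j\ne i,\ E_j(s)\text{ low}}|E_i(s)-E_j(s)-t| .
\]
Put $v=N\log C_1-\log|f_t|$, with $C_1$ a large absolute constant. Then $v\ge0$, and
\begin{equation}\label{eq:vbounds}
\Psi_1(\sH(s),t)\le\sum_{E_i(s)\text{ low}}v(E_i(s),s),\qquad\sum_{e_i<5}v(e_i,0)\le C\,\Psi_{10}(\sH_0,t).
\end{equation}

\emph{The spectral curve.} Let $\mathcal X$ be the normalization of the curve $\{f=0\}$ in $\{|z|<5,\ |s|<4\}$, with each component repeated according to its multiplicity. The function $s$ is nonconstant on each component. The points of $\mathcal X$ over a given $s$, counted with their ramification indices, list the eigenvalues of $\sH(s)$ in $|z|<5$.

By the Schwarz lemma, \eqref{eq:hyp} holds with $\theta|s|/2$ in place of $2\theta$. Evaluating it on a unit eigenvector shows that, on $\mathcal X$,
\begin{equation}\label{eq:cone}
\re z\ge-1,\qquad|\im z|\le4\theta|s| .
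\end{equation}

\emph{A test function.} Write $z=z_1+iz_2$ and $|s|=\rho=e^u$. Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Let $C_2=100+\|\chi'\|_\infty^2$. On the open set $\{0<\rho<4,\ |z_2|<5\theta\rho\}$, define
\[
h_0=\chi(z_1)\log\frac2\rho+\frac{z_2^2}{\theta\rho}+C_2\theta\rho .
\]
For $\theta$ small, the sum of the last two terms is at most $\frac1{10}$, and
\[
(\partial_{z_1}^2+\partial_{z_2}^2)h_0\ge\frac1{\theta\rho},\qquad\partial_u^2h_0\ge C_2\theta\rho,\qquad(\partial_{z_1}\partial_uh_0)^2+(\partial_{z_2}\partial_uh_0)^2\le C_2 .
\]
So the Levi form of $h_0$ in the coordinates $(z,\log s)$ is nonnegative. That is, $h_0$ is plurisubharmonic.

Let $\mu$ be the normalized Lebesgue measure on $\mathcal E$, and let $U(s)=\int\log(5/|s-s'|)\,\mu(ds')$. This function is continuous and superharmonic. For $|s|<4$ it satisfies $0\le U\le U_*:=C\log(e/|\mathcal E|)$. On $\mathcal X\setminus\{s=0\}$ put
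\[
h=\max\Big(h_0-\frac{U}{10U_*}-\frac15,\ 0\Big).
\]
By \eqref{eq:cone}, $h$ is well defined and subharmonic there. It vanishes where $z_1\ge3$ or $\rho\ge2$, so it has compact support in $\mathcal X$. Since $\log2>\frac3{10}$, it is positive near each point $(E_i(s),s)$ with $E_i(s)$ low and $s\in[\frac12,1]$. Near such a point, its Laplacian is at least $2\pi/(10U_*)$ times the lift of $\mu$.

Let $P\in\mathcal X$ lie over $s=0$, with ramification index $m_P$. Near $P$, the function $h+\log|s|$ is bounded above, so it extends subharmonically across $P$. Thus, as distributions on $\mathcal X$,
\[
\Delta h=\lambda-2\pi\sum_Pm_P\,\delta_P ,
\]
where $\lambda$ is a positive measure of compact support.

For $0<\iota<1$, the function $v_\iota=N\log C_1-\frac12\log(|f_t|^2+\iota)$ is smooth, superharmonic and nonnegative on $\mathcal X$. Hence $\int v_\iota\,\Delta h=\int h\,\Delta v_\iota\le0$. Letting $\iota\downarrow0$, monotone convergence gives $\int v\,d\lambda\le2\pi\sum_Pm_Pv(P)$. With the lower bound on $\lambda$ found above, this implies
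\[
\int\sum_{E_i(s)\text{ low}}v(E_i(s),s)\,\mu(ds)\le10\,U_*\sum_{e_i<5}v(e_i,0).
\]
Together with \eqref{eq:vbounds}, this is \eqref{eq:average}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).
\bibitem{AW} M. Aizenman and S. Warzel, \emph{Localization bounds for multiparticle systems}, arXiv:0809.3436.
\bibitem{And} P. W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev. 109 (1958).
\bibitem{BAA} D. M. Basko, I. L. Aleiner and B. L. Altshuler, \emph{Metal--insulator transition in a weakly interacting many-electron system with localized single-particle states}, Ann. Physics 321 (2006).
\bibitem{BHM} S. Bravyi, M. B. Hastings and S. Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. 51 (2010).
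\bibitem{BP} J.-B. Bru and W. de Siqueira Pedra, \emph{Microscopic conductivity of lattice fermions at equilibrium. Part II: interacting particles}, Lett. Math. Phys. 106 (2016).
\bibitem{DGHP} W. De Roeck, L. Giacomin, F. Huveneers and O. Pro\'sniak, \emph{Absence of normal heat conduction in an interacting disordered quantum chain}, preprint (2024).
\bibitem{DRH} W. De Roeck and A. Hannani, \emph{Many-body localization and Poisson statistics in the Quantum Sun model}, arXiv:2506.13511.
\bibitem{DH14} W. De Roeck and F. Huveneers, \emph{Asymptotic quantum many-body localization from thermal disorder}, Comm. Math. Phys. 332 (2014).
\bibitem{DH17} W. De Roeck and F. Huveneers, \emph{Stability and instability towards delocalization in many-body localization systems}, Phys. Rev. B 95 (2017).
\bibitem{DHMS} W. De Roeck, F. Huveneers, M. M\"uller and M. Schiulaz, \emph{Absence of many-body mobility edges}, Phys. Rev. B 93 (2016).
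\bibitem{DHP} W. De Roeck, F. Huveneers and O. Pro\'sniak, \emph{Long persistence of localization in a disordered anharmonic chain beyond the atomic limit}, preprint (2023).
\bibitem{DE} A. Dietlein and A. Elgart, \emph{Level spacing and Poisson statistics for continuum random Schr\"odinger operators}, arXiv:1712.03925.
\bibitem{EK} A. Elgart and A. Klein, \emph{Localization in the random XXZ quantum spin chain}, arXiv:2210.14873.
\bibitem{FA} L. Fleishman and P. W. Anderson, \emph{Interactions and the Anderson transition}, Phys. Rev. B 21 (1980).
\bibitem{FS} J. Fr\"ohlich and T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983).
\bibitem{GMP} I. V. Gornyi, A. D. Mirlin and D. G. Polyakov, \emph{Interacting electrons in disordered wires: Anderson localization and low-$T$ transport}, Phys. Rev. Lett. 95 (2005).
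\bibitem{Huv} F. Huveneers, \emph{Drastic fall-off of the thermal conductivity for disordered lattices in the limit of weak anharmonic interactions}, Nonlinearity 26 (2013).
\bibitem{Imb} J. Z. Imbrie, \emph{On many-body localization for quantum spin chains}, arXiv:1403.7837.
\bibitem{KLM} A. Klein, O. Lenoble and P. M\"uller, \emph{On Mott's formula for the ac-conductivity in the Anderson model}, Ann. of Math. 166 (2007), 549--577.
\bibitem{KS} F. Klopp and J. Schenker, \emph{On the spatial extent of localized eigenfunctions for random Schr\"odinger operators}, arXiv:2105.13215.
\bibitem{KP} R. Koteck\'y and D. Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986).
\bibitem{LR} E. H. Lieb and D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Comm. Math. Phys. 28 (1972).
\bibitem{Mas} V. Mastropietro, \emph{Localization in interacting fermionic chains with quasi-random disorder}, arXiv:1604.08264.
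\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young,
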